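\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ur}{\underline{r}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\pol}{\operatorname{pol}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\BdR}{B^{+}_{\mathrm{dR}}}
\newcommand{\Bmax}{B^{+}_{\max}}

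\begin{document}

\title[Ramification bound with labelled weights]{On a ramification bound of torsion semi-stable representations with labelled Hodge-Tate weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a $p$-adic field of absolute ramification index $e$ and $F$ a finite extension of $\bQ_p$ with uniformizer $\varpi$. We bound the ramification of the $\varpi^n$-torsion subquotients of an $F$-linear semi-stable representation of $G_K$ in terms of its labelled Hodge-Tate weights. If the weights at each embedding $\tau$ of $F$ lie in $\{0,\ldots,r_\tau\}$, the bound is $1+e\,c(\ur,n)$ for an explicit constant $c(\ur,n)$. For crystalline representations it is $e\,c(\ur,n)$, and we prove that this value is optimal for every $p$, $K$, $F$, $n$ and $\ur=(r_\tau)$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a complete discrete valuation field $K$ of characteristic zero whose residue field $k$ is perfect of characteristic $p$. We write $W=W(k)$, $v_K$ for the normalized valuation, $e=v_K(p)$, $G_K=\Gal(\bar K/K)$, and $\bC$ for the completion of $\bar K$. Ramification groups are numbered as in \cite{F}, so that $G_K^{(j)}$ is Serre's $G_K^{j-1}$. For a finite $G_K$-module $M$, let $u(M)$ be the infimum of the $j\geq 0$ such that $G_K^{(j)}$ acts trivially on $M$. It is the greatest upper break $u_{L/K}$ of the extension $L$ cut out by $M$.

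Suppose that $M$ is killed by $p^n$ and is a quotient of two lattices in a semi-stable representation with Hodge-Tate weights in $\{0,\ldots,r\}$. In the crystalline case, the inequality $u(M)\leq e(n+r/(p-1))$ is due to Fontaine for $r=1$ (\cite{F}), and to Fontaine and Abrashkin for $e=1$ and $r<p-1$ (\cite{F2}, \cite{Ab}). In the semi-stable case, Hattori (\cite{Ha}) obtained the bound $1+e(n+1/(p-1))$ for $r=1<p-1$ and
\begin{equation}\label{hattori}
u(M)\leq 1-p^{-n}+e\Bigl(n+\frac{r}{p-1}\Bigr)\qquad(1<r<p-1).
\end{equation}
For odd $p$, Caruso and Liu (\cite{CL2}) and then Caruso (\cite{Ca}) removed the restriction on $r$. If $r/(p-1)=p^\alpha\beta$ with $\alpha\in\bZ_{\geq0}$ and $1/p<\beta\leq1$, Caruso's bound is $1+e(n+\alpha+\max(\beta,1/(p-1)))$. \v{C}oupek (\cite{Cp}) improved this for crystalline representations when $e=n=1$.

These bounds depend on the largest weight alone. A representation with coefficients in a field $F$ has one set of weights for each embedding of $F$, and these sets may differ greatly. We show that each embedding contributes separately to the ramification, and we determine the optimal bound in the crystalline case.

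Let $F/\bQ_p$ be a finite extension with uniformizer $\varpi$, residue field $k_F$ and ramification index $e_F$. The letter $\tau$ denotes an embedding $F\to\bar K$ over $\bQ_p$, and $\bar\tau:k_F\to\bar k$ its reduction. Let $\ur=(r_\tau)$ be a family of non-negative integers with $r_{g\tau}=r_\tau$ for $g\in G_K$. We say that an $F$-linear semi-stable representation $V$ \emph{has weights $\leq\ur$} if the Hodge-Tate weights of $V\otimes_{F,\tau}\bC$ lie in $\{0,\ldots,r_\tau\}$ for all $\tau$. The cyclotomic character has weight $1$.

Let $R=\varprojlim\cO_{\bar K}/p$, with the valuation $v_R(x)=v_K(x^{(0)})/e$. Put $\bA=W(R)\otimes_{\bZ_p}\cO_F$, with its $\cO_F$-linear Frobenius $\phi$. Let $\xi_\tau$ generate the kernel of $\theta_\tau=\theta\otimes\tau:\bA\to\cO_\bC$. For $n\geq1$ and $m\geq0$, we set
\[
q_m=\prod_{j=0}^{m}\prod_\tau\phi^{-j}(\xi_\tau)^{\min(r_\tau,p^j)},\qquad
c_m=\min\{v_R(a)\mid [a]\in(\varpi^n,q_m)\}.
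\]
The sequence $c_m$ is non-decreasing, and we let $c(\ur,n)$ be its limit.

\begin{thm}\label{main}
Let $V$ be an $F$-linear semi-stable representation of $G_K$ with weights $\leq\ur$. Let $\cL\supseteq\cL'\supseteq\varpi^n\cL$ be $G_K$-stable $\cO_F$-lattices in $V$.
\begin{enumerate}
\item The group $G_K^{(j)}$ acts trivially on $\cL/\cL'$ for $j>1+e\,c(\ur,n)$.
\item If $V$ is crystalline, it acts trivially for $j>e\,c(\ur,n)$.
\item The second bound is optimal for all $K$, $F$, $\ur$ and $n$. Namely, $e\,c(\ur,n)$ is the supremum of $u(\cL/\varpi^n\cL)$ over the stable $\cO_F$-lattices $\cL$ in crystalline representations with weights $\leq\ur$.
\end{enumerate}
\end{thm}

The constant is computed as follows, where $\kappa$ runs over the embeddings $k_F\to\bar k$.

\begin{prop}\label{value}
We have
\[
c(\ur,1)=\frac1{e_F}\max_\kappa\sum_{j\geq0}\ \sum_{\bar\tau=\kappa^{p^j}}\min\Bigl(1,\frac{r_\tau}{p^j}\Bigr),
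\qquad
c(\ur,n)\leq c(\ur,1)+\frac{n-1}{e_F}.
\]
The inequality is an equality if $\ur\neq0$ and the $\tau$ with $r_\tau>0$ have distinct reductions. The last condition is automatic if $F/\bQ_p$ is unramified.
\end{prop}

For example, let $K=F$ be Galois and totally ramified over $\bQ_p$, let $n=1$, and suppose that $r=\max r_\tau\leq p$. Then
\[
e\,c(\ur,1)=\#\{\tau\mid r_\tau>0\}+\frac1{p-1}\sum_\tau r_\tau,
\]
and this replaces the term $e+er/(p-1)$ of \eqref{hattori}. In general, $c(\ur,1)$ is the average of the numbers $\log_p(1+r_\tau)$, up to an error bounded in terms of $F$. The earlier bounds involve the largest of these numbers. The case of a single embedding reads as follows.

\begin{cor}\label{analytic}
Suppose that $F\subseteq K$, that $r_\tau=r\geq1$ for the inclusion, and that $r_\tau=0$ otherwise. Put $q=\#k_F$ and let $q^s\leq r<q^{s+1}$. Then
\[
e\,c(\ur,n)=e(K/F)\Bigl(n+s+\frac{r}{q^s(q-1)}\Bigr).
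\]
\end{cor}

For $F=\bQ_p$, this is at most Fontaine's number $e(n+r/(p-1))$. By \cite[Proposition 1.3]{F}, the theorem also bounds the different.

\begin{cor}
Let $\ur\neq0$ and let $L/K$ be cut out by $\cL/\cL'$. Then $v_K(\mathfrak D_{L/K})<1+e\,c(\ur,n)$. If $V$ is crystalline, then $v_K(\mathfrak D_{L/K})<e\,c(\ur,n)$.
\end{cor}

For $F=\bQ_p$, Theorem \ref{main} (1) lacks the term $-p^{-n}$ of \eqref{hattori}. The following complement restores that term and replaces it by $-p^{-1}$.

\begin{prop}\label{secondary}
Let $F=\bQ_p$ and $p^s<r<p^{s+1}$. Let $M$ be either $\cL/\cL'$ as in the theorem or, if $r<p-1$, the representation attached in \cite{Ha} to an object of $\mathrm{Mod}^{r,\phi,N}_{/S_\infty}$ killed by $p^n$. Then
\[
u(M)\leq1-p^{-s-1}+e\Bigl(n+s+\frac r{p^s(p-1)}\Bigr).
\]
\end{prop}

As in \cite{F} and \cite{Ha}, we detect ramification by perturbing the equation of a uniformizer. We join the two equations by a family of prisms with a parameter $y$, and trivialize the prismatic $F$-crystal of $\cL$ along $y$ by Dwork's trick. The denominators of the resulting power series obey two bounds, one from the Frobenius structure and one from the crystal structure. Their greatest common divisor gives $q_m$ (Section 3), and the ramification bound follows (Section 4). In Section 5 we construct crystalline lattices for which these denominators occur.

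\section{Prismatic $F$-crystals with coefficients}

\subsection{The constant $c(\ur,n)$}
We fix $n$. The ring $\bA$ is the product of the local rings $\bA_\kappa=W(R)\otimes_{W(k_F),\kappa}\cO_F$, and $\phi$ maps $\bA_\kappa$ onto $\bA_{\kappa^p}$. We may take $\xi_\tau$ to be $\varpi-[a_\tau]$ in $\bA_{\bar\tau}$, where $a_\tau^{(0)}=\tau(\varpi)$, and $1$ in the other factors. The product of the $\xi_\tau$ generates $\ker(\theta)\bA$.

Let $x\in W(\Frac R)\otimes\cO_F$ have $\kappa$-component $\sum_i\varpi^i[x_{\kappa,i}]$. We put
\[
\pol_\kappa(x)=\max\bigl(0,\max_{i<n}(-v_R(x_{\kappa,i}))\bigr),\qquad \pol(x)=\max_\kappa\pol_\kappa(x).
\]
Thus $\pol(x)$ is the least valuation of an $a\in R$ for which $[a]x$ is integral modulo $\varpi^n$. We have
\[
\pol(xx')\leq\pol(x)+\pol(x'),\qquad\pol(\phi(x))=p\pol(x),\qquad c_m=\pol(q_m^{-1}).
\]
For a matrix we take the maximum over its entries.

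\begin{lem}\label{component}
If $\ur\neq0$, then $c_m=\pol_{\bar\tau}(q_m^{-1})$ for some $\tau$ with $r_\tau>0$.
\end{lem}
\begin{proof}
Suppose that $\kappa$ is not the reduction of such a $\tau$. Then $\phi(q_m)$ divides $q_m^p$ in $\bA_{\kappa^p}$, so $\pol_\kappa(q_m^{-1})\leq\pol_{\kappa^p}(q_m^{-1})$. We conclude by iterating.
\end{proof}

\begin{proof}[Proof of Proposition \ref{value}]
The $\kappa$-component of $q_m$ is a product $\prod_i(\varpi-[b_i])$. For each $j\leq m$ and each $\tau$ with $\bar\tau=\kappa^{p^j}$, it has $\min(r_\tau,p^j)$ factors with $v_R(b_i)=1/(e_Fp^j)$. Its inverse is
\[
\pm\prod_i[b_i]^{-1}\cdot\prod_i\sum_{l\geq0}\varpi^l[b_i]^{-l}.
\]
This gives the formula and the inequality. Under the last hypothesis, take $\kappa=\bar\tau$ as in Lemma \ref{component} for $n=1$. Exactly one $b_i$ has valuation $1/e_F$. Modulo $\varpi^n$, the term $\varpi^{n-1}[b_i]^{1-n}$ then has a larger pole than any other term of the second product, and equality follows.
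\end{proof}

\subsection{Crystals}
Let $\pi$ be a uniformizer of $K$ with Eisenstein polynomial $E$ over $W$, and let $\upi\in R$ be a system of its $p$-power roots. By a \emph{pointed prism} we mean a $p$-torsion free $\delta$-ring $A$ over $W$ with an element $f$ such that $(A,E(f))$ is a bounded prism. It is an object of the absolute prismatic site of $\cO_K$ through $\pi\mapsto f$. A $\delta$-map over $W$ is a morphism $(A,f)\to(A',f')$ if it sends $f$ into $f'+E(f')A'$.

In the semi-stable case we use the logarithmic site of \cite{DL}. There we also require that $f$ be a non-zero divisor with $\phi(f)\in f^p(1+pA)$, we give $A$ the log structure generated by $f$, and we require morphisms to send $f$ into $f'(1+E(f')A')$.

Put $\SG=W[[u]]$ with $\phi(u)=u^p$, and $\SG_F=\SG\otimes_{\bZ_p}\cO_F$. The latter is a finite product of regular local rings. Let $f\in u^\ell\SG^\times$ with $\ell\geq1$. Then $(\SG,f)$ is a pointed prism in both senses, and $\SG/E(f)$ is the integer ring of a totally ramified extension $L_f/K$ of degree $\ell$, with uniformizer $u$. Choose an embedding $L_f\subseteq\bar K$ and compatible $p$-power roots of this uniformizer, and let $L_{f,\infty}$ be the field they generate. These choices define a faithfully flat morphism $(\SG,f)\to(W(R),[\upi])$.

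For $x\in\SG_F[1/u]/\varpi^n$, the order of the pole of $x$ at $u=0$ is $e\ell\pol(x)$. Indeed $v_R(u)=1/(e\ell)$, and the lowest coefficient of $x$ remains non-zero in $W(\bar k)\otimes\cO_F/\varpi^n$.

Put $r=\max r_\tau$ and $d=E(f)$. As $\ur$ is Galois invariant, for each $a\geq0$ there is a $d_a\in\SG_F$ with
\[
d_a\bA=\prod_\tau\xi_\tau^{\min(r_\tau,a)}\bA.
\]
It is a greatest common divisor of $d^a$ and $d_r$.

Let $\cL$ be a stable $\cO_F$-lattice in $V$. Bhatt and Scholze (\cite{BS}) in the crystalline case, and Du and Liu (\cite{DL}) in the semi-stable case, attach to its dual $\cL^\vee$ a prismatic $F$-crystal $\cE$. This provides finite projective $A$-modules $\cE(A,f)$, compatible with base change, with an $\cO_F$-action and a Frobenius structure. We use the following properties.

\begin{itemize}
\item[(a)] Put $\bM=\cE(W(R),[\upi])$. We have $G_K$-equivariant identifications
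\[
(\bM\otimes W(\Frac R))^{\phi=1}=\cL^\vee,\qquad \bM\otimes_\theta\bC=V^\vee\otimes_{\bQ_p}\bC.
\]
Hence the \'etale $\phi$-module $\cE(\SG,f)[1/u]/\varpi^n$ corresponds to the restriction of $\cL^\vee/\varpi^n$ to $G_{L_{f,\infty}}$.
\item[(b)] The module $\cE(\SG,u)$ is the Kisin module of $\cL$. It is the unique finite free $\phi$-module of finite $E$-height with the given restriction to $L_{u,\infty}$ (\cite[Proposition 2.1.12]{Ki}). The representation $V$ has weights $\leq\ur$ if and only if $\phi$ preserves this module and $d_r$ kills the cokernel of its linearization (\cite[\S1.2]{Ki}). By flat descent the same then holds on every $(\SG,f)$, and it holds with $E(f)^r$ in place of $d_r$ on every pointed prism.
\item[(c)] Let $V$ be crystalline, and let $L/K$ be a finite extension such that $G_L$ acts trivially on $\cL/\varpi^n$. If $\cO_K\to A/E(f)$ extends to $\cO_L$, then $\cE(A,f)[1/E(f)]/\varpi^n$ has a $\phi$-invariant basis. This follows from the exact equivalence between Laurent $F$-crystals over $\cO_L$ and representations of $G_L$ (\cite[\S3]{BS}).
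\item[(d)] Let $V$ be crystalline, and let $I$ be the ideal sheaf of the prismatic structure sheaf given by the prisms. Then $\cE/I$ is isogenous to a direct sum of crystals $I^{-h}/I^{1-h}$, which correspond to $\bC(-h)$. Indeed, Hodge-Tate crystals up to isogeny embed fully faithfully in the semilinear $\bC$-representations of $G_K$ (\cite{AHL}).
\end{itemize}

If $\ur=0$, then $V$ is unramified and Theorem \ref{main} is trivial. From now on we assume $\ur\neq0$ and write $c=c(\ur,n)$. For $f=u$ the element $d_1$ is not a unit, so $ec_0\geq1$ already for $n=1$. Proposition \ref{value} then shows that $ec>1$.

\section{A method of Dwork}

Let $f\in u^\ell\SG^\times$ and $Y\in\SG$. If $V$ is only semi-stable, we assume $Y\in f\SG$. With $\phi(y)=y^p$, the pair $(\SG[[y]],f+yY)$ is a pointed prism. The value of $\cE$ on it is projective over the regular ring $\SG_F[[y]]$ by the Auslander-Buchsbaum formula. It is free, because $\phi$ permutes the factors of this ring transitively.

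Choose a basis $\bx$ and write $\phi(\bx)=\bx\Phi(y)$, where $\Phi(y)=\sum\Phi_iy^i$. Let $\bx(0)$ be the induced basis of $\cE(\SG,f)$. There is a unique matrix $S=\sum S_iy^i$, with the $S_i$ over the total fraction ring of $\SG_F$, such that $S_0=1$ and
\begin{equation}\label{dwork}
S\Phi_0=\Phi(y)\phi(S),\quad\text{that is,}\quad S_i=\sum_{pl\leq i}\Phi_{i-pl}\,\phi(S_l)\,\Phi_0^{-1}.
\end{equation}

\begin{prop}\label{denominator}
Put $Q_i=\prod_{j\geq0}\phi^j(d_{\lfloor i/p^j\rfloor})$. Then $Q_iS_i$ has entries in $\SG_F$.
\end{prop}
\begin{proof}
The matrix $d_r\Phi_0^{-1}$ is integral by (b). Induction with \eqref{dwork} shows that $\prod_{p^j\leq i}\phi^j(d_r)$ is a denominator of $S_i$.

We claim that $P_i=\prod_{j\geq0}\phi^j(d)^{\lfloor i/p^j\rfloor}$ is another denominator. Put $\gamma_i=y^i/P_i$ and
\[
D=\prod_{i\geq0}\SG\gamma_i\subseteq\Frac(\SG)[[y]].
\]
(Explicit prismatic envelopes of this kind are used in \cite{AKN}.) As $P_iP_l$ divides $P_{i+l}$, this is a ring containing $\SG[[y]]$. The identity $P_{pi}=d^{pi}\phi(P_i)$ gives
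\[
\phi(\gamma_i)=d^{pi}\gamma_{pi},\qquad\gamma_i^p=(P_{pi}/P_i^p)\gamma_{pi},\qquad P_{pi}/P_i^p\equiv d^{pi}\bmod p\SG.
\]
Thus $\phi$ is a Frobenius lift on $D$. Since $D$ is a product of copies of $\SG$, the pair $(D,f)$ is a pointed prism.

As $y\in dD$, both $(\SG,f)$ and $(\SG[[y]],f+yY)$ map to $(D,f)$. Hence $\bx(0)=\bx S'$ in $\cE(D,f)$ for a matrix $S'$ over $D\otimes\cO_F$. It satisfies \eqref{dwork} by compatibility with $\phi$. The morphism $D\to\SG$ taking constant terms shows that $S'_0=1$. So $S'=S$, and the claim follows.

The elements $\phi^j(d)$ are square-free and pairwise coprime in $\SG_F$, their zeros having different absolute values. Therefore the greatest common divisor of the two denominators is $Q_i$.
\end{proof}

\begin{cor}\label{growth}
We have $\pol(S_i)\leq ic$ for all $i$.
\end{cor}
\begin{proof}
Up to a unit of $\bA$ we have $Q_{p^m}=\phi^m(q_m)$, so $\pol(Q_{p^m}^{-1})=p^mc_m\leq p^mc$. Let $i=\sum i_mp^m$ be the expansion in base $p$. Then
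\[
\min(r_\tau,\lfloor i/p^j\rfloor)\leq\sum_{m\geq j}i_m\min(r_\tau,p^{m-j}),
\]
so $Q_i$ divides $\prod_mQ_{p^m}^{i_m}$.
\end{proof}

\begin{cor}\label{constancy}
Let $N>e\ell c$ be an integer with $u^{N-1}Y\in u^\ell\SG$. Then there is an isomorphism of $\phi$-modules
\[
\cE(\SG,f)[1/u]/\varpi^n\simeq\cE(\SG,f+u^NY)[1/u]/\varpi^n.
\]
\end{cor}
\begin{proof}
The substitution $y\mapsto u^N$ is a $\delta$-map, so the two modules have Frobenius matrices $\Phi_0$ and $\Phi(u^N)$. By Corollary \ref{growth}, the series $S(u^N)$ converges over $\SG_F[1/u]/\varpi^n$. By \eqref{dwork} it defines a morphism between them.

We check that it is invertible modulo $\varpi$, in each factor. The determinant of $\Phi(u^{N-1}y)$ divides a power of $f+u^{N-1}Yy$, so it is a power of $u$ times a unit. Therefore
\[
\det S(u^{N-1}y)=\prod_{j\geq0}\phi^j\bigl(\det\Phi(u^{N-1}y)/\det\Phi_0\bigr)
\]
is a power series in $u$ and $y$ congruent to $1$ modulo $y$. Its value at $y=u$ is a unit.
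\end{proof}

\section{Ramification bound}

Passing to the completed maximal unramified extension, we assume in this section that $k$ is algebraically closed. The first lemma is the argument of \cite[Proposition 1.5]{F}. It holds equally over $k((u))$.

\begin{lem}\label{krasner}
Let $L/K$ be Galois of degree $\ell>1$, and let $t$ be a uniformizer of $L$ with minimal polynomial $P$. Then $\nu=\ell u_{L/K}$ is an integer, and no $x\in L$ satisfies $v_L(P(x))=\nu-1$.
\end{lem}
\begin{proof}
Put $i_0=\max_{g\neq1}v_L(gt-t)$. By definition, $\nu=i_0+\sum_{g\neq1}v_L(gt-t)$. We may assume that $t$ is a root of $P$ nearest to $x$. With $a=v_L(x-t)$, we have
\[
v_L(P(x))=a+\sum_{g\neq1}\min(a,v_L(gt-t)).
\]
This is at least $\nu$ if $a\geq i_0$, and at most $\nu-2$ otherwise.
\end{proof}

\begin{lem}\label{kummer}
Let $L_2/L_1/K$ be finite extensions. Suppose that, for every uniformizer $t$ of $L_1$, the field $L_2$ is contained in an extension $L_1(t^{1/p^a})$. Then $L_2=L_1$.
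\end{lem}
\begin{proof}
Suppose not. Then $[L_1(t^{1/p^a}):L_2]=p^b$ with $b<a$. The norm of $t^{1/p^a}$ to $L_2$ is $t^{1/p^{a-b}}$ times a $p$-power root of unity. Hence $L_2(\mu_{p^\infty})$ contains the $p$-th roots of all uniformizers of $L_1$, and so of all its elements. The group $L_1^\times/(L_1^\times)^p$ is infinite, because $k$ is. By Kummer theory, this contradicts the fact that $\Gal(L_2(\mu_{p^\infty})/L_1(\mu_p))$ is topologically finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1) and (2)]
We may assume $\cL'=\varpi^n\cL$. Let $L$ be cut out by $\cL/\cL'$. Put $\epsilon=1$ in case (1) and $\epsilon=0$ in case (2), and suppose that $u_{L/K}>\epsilon+ec$. As in Yoshida's argument (\cite{Yo}), we replace $L$ by its composite with a large tame extension, which does not change $u_{L/K}$. With the notation of Lemma \ref{krasner}, we may then assume that
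\[
N:=\nu-1-\epsilon\ell>e\ell c.
\]
In particular $N>\ell$.

Choose $f\in u^\ell\SG^\times$ with $f(t)=\pi$. In $\cO_K[[u]]$, the series $f-\pi$ is a unit multiple of $P(u)$. Put $f_1=f+u^{\nu-1}$ and let $t_1$ be a zero of $f_1-\pi$. It is a uniformizer of an extension $L_1/K$ of degree $\ell$, and $v_L(P(t_1))=\nu-1$. By Lemma \ref{krasner}, we have $L\not\subseteq L_1$.

Let $t'$ be any uniformizer of $L_1$, and write $t_1=h(t')$ with $h\in u\SG^\times$. Then $L_{f\circ h}\simeq L$, and $L_{f_1\circ h}\simeq L_1$ by $u\mapsto t'$. We also have $f_1\circ h=f\circ h+u^NY$ with $Y\in u^{\epsilon\ell}\SG^\times$. By Corollary \ref{constancy} and (a), the representation $\cL/\cL'$ becomes trivial over $L_1(t'^{1/p^\infty})$. Lemma \ref{kummer} now gives $LL_1=L_1$, a contradiction.
\end{proof}

For the complement we pass to the field of norms, a device used for ramification estimates by Abrashkin (\cite{Ab}).

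\begin{proof}[Proof of Proposition \ref{secondary}]
In this proof we use Serre's numbering. Put $b=u(M)-1$, which we may assume positive. We have $b\leq ec$, by Theorem \ref{main} or by \cite{Ha}, and we must show $b\leq ec-p^{-s-1}$.

The extension $K_\infty=K(\pi^{1/p^\infty})$ has Herbrand function
\[
\varphi_\infty(x)=\min_{i\geq0}(ei+x/p^i)
\]
and upper breaks $e(i+1/(p-1))$ for $i\geq1$. If $b$ is one of these breaks, then $i\leq n+s$. In this case $ec-b\geq e(r-p^s)/(p^s(p-1))>p^{-s-1}$, as required.

Otherwise $G_K^b\subseteq G_{K_\infty}G_K^{b'}$ for some $b'>b$, so $G_K^b\cap G_{K_\infty}$ acts non-trivially on $M$. The isomorphism $G_{K_\infty}\simeq G_{k((u))}$ identifies $G_K^{\varphi_\infty(x)}\cap G_{K_\infty}$ with $G_{k((u))}^x$ (\cite[\S3.3]{Wi}). By \cite{Ki}, or by \cite[\S2.3]{CL1} in the second case, $M|_{G_{K_\infty}}$ is a quotient of $T/p^n$, where $T$ is attached to a free Kisin module of height $\leq r$. Let $L/k((u))$ be cut out by $T/p^n$, and let $w$ be its greatest break. Then
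\[
b\leq\varphi_\infty(w)\leq e(n+s)+w/p^{n+s}.
\]
So it suffices to prove $w\leq p^{n-1}(\gamma-1)$, where $\gamma=per/(p-1)$.

Suppose the contrary, and normalize the valuation $v$ of $R$ by $v(u)=1$. Enlarge $L$ by a tame extension, and write $L=k((t))$ and $u=f(t)$. As in the preceding proof, Lemma \ref{krasner} gives an extension $L_1=k((t_1))$ not containing $L$ such that
\[
f(t_1)=u(1+z),\qquad v(z)=w-1/\ell>p^{n-1}(\gamma-1).
\]
Let $\Phi$ be a Frobenius matrix of the Kisin module, and let $\Phi'$ be obtained from it by substituting $[u(1+z)]$ for $[u]$. Take an invertible solution of $\phi(X)=X\Phi$ over $W(\Frac R)$. Its entries lie in $W(R)$, and its stabilizer modulo $p^n$ is the kernel of the action on $T/p^n$.

Put $v_i(\sum p^a[x_a])=\min_{a\leq i}v(x_a)$. We have $v_i(E^{-r})\geq-er-ie$. From $\phi(X)^{-1}=\Phi^{-1}X^{-1}$, we get $v_i(\phi(X)^{-1})\geq-\gamma-ie$ by induction on $i$. The matrix $\Phi'-\Phi$ is divisible by $[u]([1+z]-1)$. All Witt coordinates of $[1+z]-1$ are divisible by $z$, so $v_i([1+z]-1)\geq v(z)/p^i$. Hence $B=X\Phi'\phi(X)^{-1}$ satisfies
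\[
v_{n-1}(B-1)>\min_{i<n}\bigl((p^i-1)(\gamma-1)-ie\bigr)\geq0,
\]
where we used $(p-1)(\gamma-1)\geq e$.

We now work modulo $p^n$. The limit $U=\lim_j\phi^j(B)^{-1}\cdots B^{-1}$ exists and is congruent to $1$ modulo $W_n(\mathfrak m_R)$. It satisfies $\phi(UX)=UX\Phi'$. Transport of structure by $t\mapsto t_1$ shows that $G_{L_1}$ fixes $UX$. For $g\in G_{L_1}$, the matrix $g(X)X^{-1}=g(U)^{-1}U$ lies over $\bZ/p^n$ and is congruent to $1$ modulo $W_n(\mathfrak m_R)$, so it equals $1$. Thus $G_{L_1}$ acts trivially on $T/p^n$. The fields $L$ and $L_1$ have the same degree, hence the same maximal tame subextension. So $L\subseteq L_1$, a contradiction.
\end{proof}

\section{Sharpness of the bound}

We return to a general perfect field $k$, and consider crystalline representations only. Each $\tau$ gives a map $\bA\to\BdR$ lifting $\theta_\tau$. If $r_\tau>0$, the image of $q_m$ is a uniformizer, and we put
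\[
\lambda_{m,\tau}=\theta\bigl(q_m/([\upi]-\pi)\bigr)\in\bC^\times.
\]

\subsection{A lower bound}
Let $H$ be the endomorphism of $V^\vee\otimes\bC$ which acts by $h$ on the summands $\bC(-h)$. Consider $\phi^{-m}(\bM)\subseteq\bM\otimes W(\Frac R)$. It agrees with $\bM$ after inverting $\phi^{-1}(d),\ldots,\phi^{-m}(d)$. Hence
\[
\Lambda_{m,\tau}=\phi^{-m}(\bM)\otimes_{\bA,\theta_\tau}\cO_\bC
\]
is a lattice in $V^\vee\otimes_{F,\tau}\bC$.

\begin{prop}\label{lower}
Let $V$ be crystalline with weights $\leq\ur$. Suppose that $\lambda_{m,\tau}H(\Lambda_{m,\tau})\not\subseteq\mathfrak m_\bC\Lambda_{m,\tau}$ for every $\tau$ with $r_\tau>0$. Then
\[
\max(1,u(\cL/\varpi^n\cL))\geq ec_m-ern/p^m.
\]
\end{prop}
\begin{proof}
We may assume that $k$ is algebraically closed. Let $L$ be the composite of the field cut out by $\cL/\varpi^n\cL$ with a large tame extension. The left-hand side is then $u_{L/K}$. Take $\ell$, $t$, $P$, $i_0$, $\nu$ as in Lemma \ref{krasner}, and $f\in u^\ell\SG^\times$ with $f(t)=\pi$. Form the matrix $S$ of Section 3 with $Y=1$. We estimate $S_{p^m}$ from both sides.

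\emph{Step 1: the matrix $dS_1$ modulo $d$ represents $E'(\pi)H$.} For any Hodge-Tate crystal $\bar\cE$, compose
\[
\bar\cE(\SG[[y]],f+y)\to\bar\cE(D,f)=\bar\cE(\SG,f)\otimes D/d
\]
with minus the coefficient of $\gamma_1=y/d$. As $y\in dD$, this factors through an endomorphism of $\bar\cE(\SG,f)$, functorial in $\bar\cE$. (It is a form of the Sen operator of \cite{BL}.) For $\cE/I$ its matrix is $dS_1$, since $\bx=\bx(0)S^{-1}$. For $I^{-h}/I^{1-h}$ it is $hE'(\pi)$, since
\[
E(f+y)^{-h}=d^{-h}(1-hE'(f)\gamma_1+\cdots).
\]
The claim follows from (d).

\emph{Step 2: we have $\pol(S_{p^m})\geq p^mc_m$.} Put $C=\Phi_0\phi(\Phi_0)\cdots\phi^{m-1}(\Phi_0)$, so that $\phi^m(\bx(0))=\bx(0)C$. The matrix $S_l$ has no pole along $\phi^j(d)$ if $l<p^j$. So \eqref{dwork} shows, by induction on $m$, that $S_{p^m}-C\phi^m(S_1)C^{-1}$ has no pole along $\phi^m(d)$. By Step 1, $\theta_\tau(q_m\phi^{-m}(S_{p^m}))$ is therefore the matrix of $\theta_\tau(q_m/d)E'(\pi)H$ in the basis $\phi^{-m}(\bx(0))$ of $\Lambda_{m,\tau}$.

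Since $d/E([\upi])\in W(R)^\times$, this endomorphism is a unit multiple of $\lambda_{m,\tau}H$. The matrix $q_m\phi^{-m}(S_{p^m})$ has entries in $\bA$ by Proposition \ref{denominator}. By hypothesis, one of them is a unit in the local ring $\bA_{\bar\tau}$. Lemma \ref{component} gives the claim.

\emph{Step 3: an upper estimate.} Put $N=\nu+2$ and
\[
B=\SG[[y]]/E(f+u^Ny)=\cO_K[[u,y]]/(f+u^Ny-\pi).
\]
This ring is $u$-adically complete and $u$-torsion free, and $B/u^N=\cO_L[[y]]/t^N$. The identity $P(t+t^{i_0+1}Z)=\prod_g(t-gt+t^{i_0+1}Z)$ shows that
\[
P(u+u^{i_0+1}Z)\equiv(\text{unit})\cdot u^{\nu+1}Z\mod u^{\nu+2}B[Z].
\]
Dividing by $u^{\nu+1}$ and applying Hensel's lemma, we find a root of $P$ in $B$. Thus $\cO_K\to B$ extends to $\cO_L$.

As $N>\ell$, inverting $E(f+u^Ny)$ modulo $\varpi^n$ amounts to inverting $u$. By (c), there is an invertible matrix $\Gamma(y)$ over $\SG_F[[y]][1/u]/\varpi^n$ with $\Phi(u^Ny)\phi(\Gamma)=\Gamma$. The uniqueness in \eqref{dwork} gives $S(u^Ny)=\Gamma(y)\Gamma(0)^{-1}$ modulo $\varpi^n$. So $S(u^Ny)$ has a pole of finite order $a$ along $u=0$.

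By (b), the pole of $\Phi(u^Ny)^{-1}$ has order at most $e\ell rn$. Hence \eqref{dwork} yields $pa\leq a+e\ell rn$, and so $a\leq e\ell rn$. Looking at the coefficient of $y^{p^m}$, we obtain
\[
e\ell\pol(S_{p^m})\leq p^mN+e\ell rn.
\]
With Step 2, this gives $ec_m\leq u_{L/K}+2/\ell+ern/p^m$. Finally let $\ell\to\infty$.
\end{proof}

\subsection{A chain of modules}
Fix $m$. From now on we use the pointed prism $(\SG,u)$, so that $d=E$ and $u=[\upi]$. Let $\fN_{-1}$ be the module of polynomials of degree at most $p^m$ in $\SG_F[X]$. We let $\phi$, and after extension of scalars $G_K$, act on coefficients only.

Put $\Pi_i=\prod_{j=0}^i\phi^j(E)^r$. For $0\leq i\leq m$, let $\fN_i$ be the module of those $x\in\bigl(\prod_{j=0}^i\phi^j(d_r)\bigr)^{-1}\fN_{-1}$ which satisfy
\begin{equation}\label{chain}
\Pi_ix\in\bigl(X^{p^{j+m-i}}-u^{p^j},\ \phi^j(E)\bigr)^r\,\SG_F[X][1/p]\qquad(0\leq j\leq i).
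\end{equation}
It contains $\fN_{-1}$. It is a submodule of a free module with $p$-torsion free quotient, so it has depth two and is free. As $\phi$ is flat, $\phi^*\fN_{i-1}$ is defined by the same conditions with the index $j=0$ omitted, both in the product of the $\phi^j(d_r)$ and in the list \eqref{chain}. Hence
\[
d_r\fN_i\subseteq\phi^*\fN_{i-1}\subseteq\fN_i.
\]
The ideals occurring in the definition become $G_K$-stable over $\bA$. Since $\SG_F\to\bA$ is flat, $\fN_i\otimes\bA$ is $G_K$-stable.

Let $\mathbf b$ be the monomial basis of $\fN_{-1}$. Choose a basis $\mathbf n_i$ of $\fN_i$ and write $\mathbf b=\mathbf n_iB_i$. Put $B_{-1}=1$, and $B_i=\phi(B_{i-1})$ for $i>m$. Then $\Psi_i=B_i\phi(B_{i-1})^{-1}$ and $d_r\Psi_i^{-1}$ have entries in $\SG_F$. For $g\in G_K$, the matrix $B_i\,g(B_i)^{-1}$ is invertible over $\bA$.

\begin{lem}\label{model}
Let $r_\tau>0$, and let $\Lambda$ be the base change of $\fN_m$ by $\theta_\tau\circ\phi^{-m}:\SG_F\to\cO_\bC$. Then $\Lambda[1/p]$ is a Hodge-Tate representation of the stabilizer of $\tau$, and $\lambda_{m,\tau}H(\Lambda)\not\subseteq\mathfrak m_\bC\Lambda$.
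\end{lem}
\begin{proof}
The base change of $\fN_m$ to $\BdR$ by $\phi^{-m}$ and $\tau$ is
\[
\BdR[X]_{\deg<p^m}\ \oplus\ \BdR\cdot\frac{X^{p^m}-\pi}{[\upi]-\pi}.
\]
So $\Lambda[1/p]=\bC^{p^m}\oplus\bC(-1)$, and $H$ is the projection onto the second summand. By \eqref{chain} with $i=m$, the substitution $X\mapsto u$ maps $\fN_m$ into $\SG_F$. It induces a linear form $\ev:\Lambda\to\cO_\bC$, whose extension to $\Lambda[1/p]$ sends the displayed generator of the second summand to $1$.

Let $\tilde\phi$ be the Frobenius lift on $\SG[X]$ with $\tilde\phi(X)=X^p$. Define polynomials $\Theta_i\in\SG[X]$ by
\[
\Theta_0=X-u,\qquad \Theta_{i+1}=\frac1p\bigl(E^{p^{i+1}}\tilde\phi(\Theta_i)-\phi^{i+1}(E)\Theta_i^p\bigr).
\]
By induction, $\Theta_i$ has degree $p^i$, and its leading coefficient is a unit, as one sees at $u=0$. Induction also gives
\[
\Theta_i\in\bigl(X^{p^j}-u^{p^j},\ \phi^j(E)\bigr)^{p^{i-j}}\,\SG[X][1/p]\qquad(0\leq j\leq i).
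\]
The element $\Pi_m/Q_{p^m}$ is divisible by $\phi^j(E)^{r-\min(r,p^{m-j})}$. Therefore $\Theta_m/Q_{p^m}\in\fN_m$. Let $x$ be its image in $\Lambda$. As $\phi^{-m}(Q_{p^m})$ is a unit multiple of $q_m$, the number $\ev(Hx)$ is a unit multiple of $\lambda_{m,\tau}^{-1}$. This proves the lemma.
\end{proof}

\subsection{Construction of crystalline lattices}
We now close the chain into a cycle.

\begin{prop}\label{construction}
For every $m$, there is a crystalline representation with weights $\leq\ur$ and a stable $\cO_F$-lattice in it which satisfy the hypothesis of Proposition \ref{lower}.
\end{prop}
\begin{proof}
Let $\mathcal B$ be the Banach algebra of power series over $W\otimes_{\bZ_p}F$ converging for $|u|\leq|\pi|$, with $\|\sum a_iu^i\|=\max|a_i||\pi|^i$. It maps continuously to $\Bmax\otimes_{\bQ_p}F$. Recall that $\Bmax$ is a $\phi$-stable subring of $\BdR$ in which $W(R)$ is closed (\cite[III.2]{Co}).

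Choose a monic $\Delta\in uW[u]$ with all roots in this disc, such that $E^{r+1}$ divides $\phi^i(\Delta)$ for $1\leq i\leq m+1$. This is possible because $\prod_{\zeta^{p^i}=1}E(\zeta u)$ is a polynomial in $u^{p^i}$. Put $\eta=|p||\pi|^{\deg\Delta}$. Let $\mathcal Z$ be the set of square matrices $Z$ of size $p^m+1$ over $\mathcal B$ such that
\begin{itemize}
\item $Z\equiv1\bmod\Delta$ and $\|Z-1\|\leq\eta$,
\item $\varepsilon(g)=Z\,g(Z)^{-1}$ has entries in $\bA$ for all $g\in G_K$.
\end{itemize}
This set is closed and contains $1$.

Let $Z\in\mathcal Z$ and $0\leq i\leq m$. Computing in $\BdR$, we see that $\phi^{i+1}(\varepsilon(g))-1$ is divisible in $\bA$ by $\phi^j(E)^{r+1}$ for $0\leq j\leq i$. It is thus divisible by the product of these elements. Since $\Pi_i\,g(B_i)^{-1}$ is integral, the cocycle
\[
\varepsilon_i(g)=B_i\,\phi^{i+1}(\varepsilon(g))\,g(B_i)^{-1}
\]
has entries in $\bA$, and
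\begin{equation}\label{congruence}
\varepsilon_m(g)\equiv B_m\,g(B_m)^{-1}\mod\phi^m(E).
\end{equation}
For $i>m$, the same formula defines $\varepsilon_i=\phi(\varepsilon_{i-1})$, which is again integral.

For a large integer $l$, put
\[
\Omega(Z)=B_{m+l}\,\phi^{m+l+1}(Z)\,B_{m+l}(0)^{-1}=\phi^l\bigl(B_m\phi^{m+1}(Z)B_m(0)^{-1}\bigr).
\]
The matrix in parentheses has constant term $1$, and it is bounded and Lipschitz in $Z$. The operator $\phi^l$ has norm at most $|\pi|^{p^l-1}$ on $u\mathcal B$. So we can fix $l$ such that $\Omega$ is a contraction with $\|\Omega(Z)-1\|\leq\eta$ on $\mathcal Z$.

Let $U(Z)$ be the remainder of $\Omega(Z)$ under Weierstrass division by $\Delta$. Taking remainders does not increase norms. By the choice of $\eta$, the matrix $U(Z)$ lies over $\SG_F$ and is congruent to $1$ modulo $p$. The matrix $U(Z)^{-1}\Omega(Z)$ belongs to $\mathcal Z$, because its cocycle is $U(Z)^{-1}\varepsilon_{m+l}(g)\,g(U(Z))$. The map $Z\mapsto U(Z)^{-1}\Omega(Z)$ is a contraction of $\mathcal Z$. Let $Z$ be its fixed point and put $U=U(Z)$, so that $UZ=\Omega(Z)$.

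Let $\mathfrak M$ be the direct sum of free $\SG_F$-modules of rank $p^m+1$ with bases $\bx_0,\ldots,\bx_{m+l}$, and set
\[
\phi(\bx_{i-1})=\bx_i\Psi_i\quad(1\leq i\leq m+l),\qquad\phi(\bx_{m+l})=\bx_0\Psi_0\,\phi(U)^{-1}.
\]
The cokernel of the linearized Frobenius is killed by $d_r$. Let $G_K$ act semilinearly on $\mathfrak M\otimes\bA$ by $g(\bx_i)=\bx_i\varepsilon_i(g)$. This action is continuous, and the stabilizer of $\upi$ fixes $\mathfrak M$. The vectors $\mathbf s_i=\bx_iB_i\phi^{i+1}(Z)$ over $\Bmax\otimes F$ are $G_K$-invariant and linearly independent. They satisfy
\[
\phi(\mathbf s_{i-1})=\mathbf s_i,\qquad\phi(\mathbf s_{m+l})=\mathbf s_0\,\phi(B_{m+l}(0)).
\]
Hence the action commutes with $\phi$, and
\[
\cL^\vee=(\mathfrak M\otimes W(\Frac R))^{\phi=1}
\]
is a free $\cO_F$-representation of $G_K$ of the same rank as $\mathfrak M$.

We have $\mathfrak M\otimes\bA\subseteq\cL^\vee\otimes W(R)$. So the $\mathbf s_i$ give a full set of invariants in $\cL^\vee\otimes\Bmax$, and $V=\cL[1/p]$ is crystalline. By (b), the Kisin module of $\cL$ is $\mathfrak M$, and $V$ has weights $\leq\ur$. In particular $\bM=\mathfrak M\otimes\bA$.

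The vectors $\phi^{-m}(\bx_m)$ span a Galois stable direct summand of $\Lambda_{m,\tau}$. By \eqref{congruence}, it is equivariantly isomorphic to the lattice $\Lambda$ of Lemma \ref{model}. That lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (3)]
By Propositions \ref{lower} and \ref{construction}, for each $m$ there is a lattice $\cL$ of the required kind with $\max(1,u(\cL/\varpi^n\cL))\geq ec_m-ern/p^m$. The right-hand side tends to $ec$, which is greater than $1$. Together with (2), this proves the assertion.
\end{proof}

\begin{rmk}
Theorem \ref{main} places the optimal semi-stable bound between $e\,c(\ur,n)$ and $1+e\,c(\ur,n)$. The upper value is attained for $F=\bQ_p$ and $r=1$ by the Tate curve (\cite{Ha}), but not in the situation of Proposition \ref{secondary}. We have not determined the exact position in this interval for general $\ur$, nor whether the supremum in Theorem \ref{main} (3) is always attained.
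\end{rmk}

\end{document}
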